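\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\def\la{\langle}
\def\ra{\rangle}
\def\bA{\mathbb A}
\def\bF{\mathbb F}
\def\bO{\mathbb O}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fn{\mathfrak n}
\def\bt{\mathbf t}
\def\ba{\mathbf a}
\def\Gr{\mathrm{Gr}}
\def\Hk{\mathrm{Hk}}
\def\Sht{\mathrm{Sht}}
\def\Fr{\mathrm{Fr}}
\def\WF{\mathrm{WF}}
\def\IC{\mathrm{IC}}
\def\Ad{\operatorname{Ad}}
\def\Res{\operatorname{Res}}
\def\Hom{\operatorname{Hom}}
\def\Ind{\operatorname{Ind}}
\def\pH{{}^p\!H}
\newcommand{\sect}[1]{\bigskip\begin{center}\bf #1\end{center}}
\newcommand{\stm}[1]{\medskip\noindent{\bf #1}.}
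\newcommand{\pf}{\medskip\noindent{\it Proof}. }
\newcommand{\epf}{\hfill$\square$\medskip}

\title{\bf Local Wave Front Sets and the Ramanujan Conjecture over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the wave front set of a single local component of a discrete automorphic representation bounds the exponents of all its other components. The group is split, the ground field is a function field of characteristic greater than three times the Coxeter number, and the bound is the one predicted by the conjectures of Arthur and Jiang. In particular one generic component, however ramified, forces the representation to be cuspidal and tempered at every place. No conjecture is assumed.
\end{abstract}

\sect{1.\ \ Introduction}

A cuspidal representation of a reductive group $G$ over a global field $k$ need not be tempered, and the Ramanujan conjecture is usually made for the generic ones. Shahidi \cite{Sh} explained this by means of Arthur's conjectures. Assuming the local Langlands correspondence for Levi subgroups, he showed that the $L$--packet inside a local Arthur packet has a generic member only if the parameter is tempered \cite[Theorem 5.1]{Sh}. Assuming a conjecture of Arthur and Clozel, he deduced that a cuspidal representation over a number field which is generic at every place is tempered at almost every place \cite[Theorem 6.2]{Sh}. The remaining places required one more conjecture.

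The local theorem has two conjectural refinements, for which we refer to \cite{LS}. The enhanced Shahidi conjecture replaces the $L$--packet by the whole Arthur packet. Jiang's conjecture then replaces genericity by an arbitrary nilpotent orbit $\bO$: if $\bO$ meets the wave front set of a member of the packet, the orbit of the Arthur $SL_2$ should lie in the closure of the Barbasch--Vogan dual $d(\bO)$. Much is known for classical groups \cite{AC,HLL,JL,LS}, and there are conditional results in general \cite{Lo}.

The Arthur $SL_2$ of an automorphic representation is the same at all places. These conjectures therefore make a prediction in which no packet appears: one large local component should force all the others to be close to tempered. We prove this prediction for split groups over function fields whose characteristic exceeds three times the Coxeter number. Let $h_{\bO}$ be the dominant neutral element of $d(\bO)$. Our main result (Theorem 6.1) is:

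{\it Let $\pi$ be a discrete automorphic representation of $G(\bA_k)$, let $v$ be any place, and suppose that $\bO$ meets the wave front set of $\pi_v$. Then at every place $u\ne v$ the real parts of the exponents of $\pi_u$ are bounded by $h_{\bO}/2$.}

Both $\pi_v$ and $\pi_u$ may be arbitrarily ramified. For the regular orbit we have $h_{\bO}=0$, and we obtain (Corollary 7.1):

{\it A discrete automorphic representation which is generic at one place is cuspidal and is tempered at every place.}

Thus, in this setting, the conclusion of \cite[Theorem 6.2]{Sh} holds unconditionally and at all places, its hypothesis is needed at one place only, and it is the extreme case of a bound valid for every nilpotent orbit.

Here is what was known over function fields. Sawin and Templier \cite{ST} proved temperedness at unramified places under a supercuspidality and a base change hypothesis. Ciubotaru and Harris \cite{CH} proved it given one tempered component and one generic unramified component. Gaitsgory, Lafforgue and Raskin \cite{GLR} proved the Arthur--Ramanujan conjecture for everywhere unramified forms. The closest results are in two preprints of OpenAI. The first \cite{OA1} attaches to each cuspidal representation of a split semisimple group a nilpotent orbit which governs its Satake parameters. For adjoint simple groups it deduces temperedness at unramified places from one generic {\it unramified} component. The second \cite{OA2} treats the ramified places of {\it globally} generic representations of adjoint exceptional groups. Unlike ours, these two results hold in every characteristic. We use \cite{OA1} only to reformulate our theorem in Corollary 7.2.

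The theorem falls short of the full expectation. It says nothing about number fields, non--split groups or small characteristic. Moreover it compares the Arthur $SL_2$ with $d(\bO)$ through their neutral elements, which is in general weaker than comparing them in the closure order.

The proof is geometric. The hypothesis at $v$ provides a character of a compact open subgroup, and hence a category of equivariant sheaves on a stack of $G$--bundles. We bound the cohomological amplitude of the Hecke functors on this category in terms of $h_{\bO}$. Cohomology in too high a degree is killed by a generalized Whittaker transform at a moving unramified point, and letting that point tend to $v$ shows that it is zero. Deligne's theory of weights and a point count then turn amplitudes into eigenvalues.

Several ideas come from earlier work. The use of vanishing theorems for Hecke kernels is due to \cite{ST}. The relation between Whittaker averaging and exactness of Hecke functors, and its independence of the point, are due to F{\ae}rgeman and Raskin \cite{FR1,FR2} for $D$--modules; see \cite{Ta2} for tame level. Our compact subgroups are variants of those of Rodier and M{\oe}glin--Waldspurger \cite{Ro,MW1}, and the Fourier transform argument in Lemma 4.4 is close to that of \cite{Ra}. The point count follows the method of Langlands and Kottwitz. A trace identity of the same kind, proved by Lang's theorem and combined with weights and with amplitude bounds linear in a neutral element, is central to \cite{OA1}.

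Section 2 contains the definitions and the local harmonic analysis. Section 3 studies one sheaf on the affine Grassmannian; this is where $d(\bO)$ enters. The amplitude bounds are proved in Section 4 and the point count is made in Section 5. The main theorem is proved in Section 6, and Section 7 gives its consequences.

\sect{2.\ \ Preliminaries}

Let $k$ be the function field of a smooth projective geometrically connected curve $X$ over $\bF_q$, of characteristic $p$, and let $\bF=\overline{\bF}_q$. For a place $z$ we write $k_z,\cO_z,t_z,q_z$ for the completion, its integers, a uniformizer and the order of the residue field. Let $G$ be a split connected reductive group over $\bF_q$, with Borel subgroup $B=TU$, Weyl group $W$, half sum of positive roots $\rho$ and dual group $\widehat G$. We assume throughout:

(2.1) {\it $p$ is greater than three times the Coxeter number of each simple factor of $G$.}

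This condition passes to Levi subgroups and has the following standard consequences (cf.\ \cite{Pr}). The Lie algebra $\fg$ has a perfect invariant form $\la\,,\ra$, unipotent radicals have exponential maps, and the geometric nilpotent orbits are classified and ordered as over $\mathbb C$. A nilpotent $e\in\fg(k_v)$ can be conjugated so that it lies in $\fg_{-2}$, where $\fg=\bigoplus\fg_i$ is the grading by its Dynkin cocharacter $\gamma\in X_*(T)$. The map $\operatorname{ad}e\colon\fg_i\to\fg_{i-2}$ is injective for $i\ge1$ and surjective for $i\le1$, and $-\gamma$ is optimal for $e$ in the sense of Kempf. We put $\fn=\fg_{\ge2}$ and $N=\exp\fn$.

The duality $d$ of \cite{BV} reverses the closure order, satisfies $d^2(\bO)\ge\bO$, and carries saturation from a Levi subgroup to induction. We regard $h_{\bO}$ as a dominant element of $X^*(T)$. It is conjugate to $-h_{\bO}$. The largest eigenvalue of a neutral element on a representation is one less than the order of nilpotence of the orbit there. Hence the closure order implies the dominance order on neutral elements.

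Let $K_z(m)\subset G(\cO_z)$ be the principal congruence subgroup of level $m$. For $a\le b\le3a$, the truncated logarithm identifies $K_z(a)/K_z(b)$ with $t_z^a\fg(\cO_z)/t_z^b\fg(\cO_z)$, with the group law $Z+Z'+\frac12[Z,Z']$. Fix a non--trivial character $\psi$ of $\bF_q$. At the place $v$ write $t=t_v$ and $\psi_v(a)=\psi(\operatorname{tr}\Res a\,dt)$. For $e\in\fg(k_v)$, $r\ge0$ and $m$ large,
$$\chi_{e,m,r}(g)=\psi_v(t^{-m}\la e,\log g\ra)$$
is a character of $K_v(m-r)$.

\stm{Definition 2.2} {\it The wave front set $\WF(\sigma)$ of a smooth representation $\sigma$ of $G(k_v)$ is the set of nilpotent $e\in\fg(k_v)$ such that, for every $r$, the character $\chi_{e,m,r}$ occurs in $\sigma$ for infinitely many $m$.}

This set is stable under $G(k_v)$ and under multiplication by $t^{\pm1}$.

\stm{Definition 2.3} {\it Let $h\in X^*(T)$ be dominant. A representation $\sigma$ of $G(k_u)$ of finite length is $h$--bounded if, for every dominant $\nu\in X_*(T)$, the eigenvalues of $\nu(t_u)$ on the normalized Jacquet module of $\sigma$ along the standard parabolic defined by $\nu$ have absolute value at most $q_u^{\la h,\nu\ra/2}$.}

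By Casselman's criterion, $0$--bounded means tempered. Let $K=K_u(m)$, $m\ge1$, have volume $1$. The non--zero eigenvalues of $q_u^{-\la\rho,\nu\ra}1_{K\nu(t_u)K}$ on $\sigma^K$ are among those in the definition. If $m$ is large enough they exhaust them, for all $\nu$ \cite{Ca}.

\stm{Lemma 2.4} {\it (a) If $\sigma$ has a non--zero functional transforming under $N(k_v)$ by $\psi_v(\la e,\log\cdot\,\ra)$, then $e\in\WF(\sigma)$. In particular the regular orbit meets the wave front set of a generic representation.

(b) Let $P$ be a standard parabolic with Levi subgroup $M$, and suppose that $\bO$ meets $\WF(\Ind_P^G\tau)$. Then some orbit $\bO_M$ meeting $\WF(\tau)$ has the following property: at any place, induction carries $h_{\bO_M}$--bounded representations to $h_{\bO}$--bounded ones.}

\pf (a) Let the functional be non--zero on $\xi$. Conjugate the pair $(K_v(2j-r),\chi_{e,2j,r})$ by $\gamma(t)^{-j}$. On the part of this group in $N(k_v)$, the character is the given one. It is trivial on the remaining root and torus factors, and these fix $\xi$ when $j$ is large. So the projection of $\xi$ to the isotypic space has the same value under the functional as $\xi$.

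(b) Let $e\in\bO$ be an integral element of the wave front set. By Mackey's formula, for each $r$ there is $g_r\in G(\cO_v)$ such that $\Ad(g_r)e$ lies in $\operatorname{Lie}P$ modulo $t^r$, and its Levi component defines characters occurring in $\tau$ for infinitely many $m$. Passing to a limit of the $g_r$, we find a conjugate of $e$ in $\operatorname{Lie}P$ whose Levi component lies in $\WF(\tau)$. Let $\bO_M$ be the orbit of this component, so that $\bO\le\Ind\bO_M$. If $\bO'=\widehat G\cdot d(\bO_M)$, then $d(\bO')=\Ind d^2(\bO_M)\ge\bO$. Hence $\bO'\le d^2(\bO')\le d(\bO)$, and $\la h_{\bO_M},w\nu\ra\le\la h_{\bO},\nu\ra$ for all dominant $\nu$ and $w\in W$. Now apply the geometric lemma for Jacquet modules of induced representations.\epf

We next extract from $e\in\WF(\sigma)$ the character that will be used. After conjugating and scaling, we may assume that $e\in\fg_{-2}(\cO_v)$ and that the integers $m=2n$ in Definition 2.2 can be taken even. Put
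$$\fn_0=\{Z\in\fn(k_v):[Z,e]\in t^n\fg(\cO_v)\},\qquad \fn_1=\Ad(\gamma(t))^{-1}\fn_0 .$$
These are graded lattices, and $t^n\fn(\cO_v)\subset\fn_0\subset\fn_1\subset t^{n-c}\fn(\cO_v)$ for a constant $c$ independent of $n$. Let $N_i=\exp\fn_i$ and $J=N_0K_v(n)$.

\stm{Lemma 2.5} {\it There are $n>3c$ and $e'\in e+t^c\fg_{\ge0}(\cO_v)$ such that
$$\eta(g)=\operatorname{tr}\Res t^{-2n}\la e',\log g\ra\,dt$$
is a homomorphism $J\to\bF_q$, and $\chi=\psi\circ\eta$ occurs in $\sigma$.}

\pf Take $r$ large, and then $n$ large such that $\chi_{e,2n,r}$ occurs. The group $K_v(n-c)/K_v(2n)$ is nilpotent of class at most two. By the orbit method, $\sigma$ contains its irreducible representation attached to $t^{-2n}e'$, for some $e'\equiv e\bmod t^r$. The map $(g,Z)\mapsto\Ad(g)(e+Z)$ on $G\times\fg_{\ge0}$ is submersive at $(1,0)$. Since $r$ is large, we may conjugate by $G(\cO_v)$ so that $e'\in e+t^c\fg_{\ge0}(\cO_v)$. Then $e'$ is orthogonal to $[\fn,\fn]$, and $[e',\fn_0]\subset t^n\fg(\cO_v)$. So $\log J$ is isotropic for $t^{-2n}e'$, and the representation attached to this element contains $\chi$.\epf

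The group $J/K_v(2n)$ is the group of $\bF_q$--points of a connected unipotent group $\mathbf J$, and $\eta$ comes from a homomorphism $\mathbf J\to\mathbb G_a$.

\sect{3.\ \ A Generalized Whittaker Sheaf}

In Sections 3--5 the group $G$ is semisimple and simply connected. We fix $e$ and $(J,\eta)$ as above, let $\bO$ be the orbit of $e$, and put $h=h_{\bO}$. For a representation $V$ of $\widehat G$, let $|V|$ be the largest eigenvalue of $h$ on $V$. Sheaves have coefficients in $\overline{\mathbb Q}_\ell\cong\mathbb C$, and $\cL_\psi$ is the Artin--Schreier sheaf. The letter $C$ denotes constants which may depend on $G$, $X$, $e$ and the level, but not on any sheaf, representation of $\widehat G$ or coweight.

Let $\Gr=G(\bF((\varpi)))/G(\bF[[\varpi]])$, and let $S_V$ be the Satake sheaf of $V$, pure of weight $0$. Choose $e_0\in\fg_{-2}(\bF)$ in $\bO$. The orbit of the base point under
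$$N^\flat=\exp\bigoplus_{i\ge2}\varpi^{-\lfloor i/2\rfloor}\fg_i[[\varpi]]$$
is an affine space $\cS$, on which $\Res\la e_0,\log\cdot\,\ra d\varpi$ is a function. Let $\cW$ be the extension by zero of the pullback of $\cL_\psi$, normalized to be perverse of weight $0$ on $\cS$.

Let $\mathbf P$ be the parahoric with Lie algebra $\bigoplus_i\varpi^{-\lfloor i/2\rfloor}\fg_i[[\varpi]]$. Its reductive quotient is the pseudo--Levi subgroup $H$ with Lie algebra $\fh=\bigoplus\fg_{2i}$. Let $Q$ be the parabolic of $H$ with Lie algebra $\fh_{\le0}$, and let $N_H=\exp\fh_{\ge2}$, with the character defined by $e_0$. The $\mathbf P$--orbit of the base point fibers over $H/Q$, and $\cS$ is the inverse image of the open cell $N_H\subset H/Q$.

\stm{Proposition 3.1} {\it The extensions of $\cW|_{\cS}$ by zero and by derived direct image coincide. The same holds for the corresponding sheaf on $N_H\subset H/Q$.}

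\pf For $\mu\in X_*(T)$ put $\lambda=\mu+\gamma/2$, which is integral on the roots of $H$. The orbit $\mathbf P\varpi^\mu$ fibers over the variety of conjugates $Q'$ of the parabolic with Lie algebra $\fh^{\lambda\le0}$. By equivariance, the direct image has zero stalk over $Q'$ unless the character is trivial on $N_H\cap Q'$. In that case the nilradical of $\operatorname{Lie}Q'$ meets $e_0+\fh_{\ge0}$. Acting by $s^2\Ad\gamma(s)$ and letting $s\to0$, we see that $e_0$ lies in the nilradical of the limit $Q''$ of $\gamma(s)Q'\gamma(s)^{-1}$. This nilradical is conjugate to $\fh^{\lambda\le-1}$.

Optimality of $-\gamma$ now gives $\|\lambda\|\ge\|\gamma/2\|$. But the orbits in the boundary of the orbit of the base point have $\|\lambda\|<\|\gamma/2\|$, since going down in the Bruhat order decreases the distance in the building. So $\mu=0$. Then $Q''=Q$ by uniqueness of the optimal parabolic, and the points which flow to $Q$ form the open cell.\epf

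\stm{Proposition 3.2} {\it $\Hom(\cW,\cW*S_V[j])=0$ for $j>|V|+C$.}

Let $B_H\subset Q$ be a Borel subgroup containing $T$, and $I\subset\mathbf P$ the corresponding Iwahori. After a translation we may regard $I$ as standard. Then the Weyl group $W_H$, with longest element $w_H$, is a standard parabolic subgroup of the affine Weyl group. We use three known results.

(3.3) For $x\in W_H$ let $\bO_H(x)\subset\fh$ be the special orbit of its two--sided cell, normalized so that $\bO_H(1)$ is regular. Over any finite field of definition, consider the representation of the finite group of rational points of $H$ generated by the trace function of $\IC_x$ on $H/B_H$. {\it If it contains the character of $N_H$ defined by $\pm e_0$, then $e_0\in\overline{\bO_H(x)}$.} This is Lusztig's theorem on generalized Gelfand--Graev representations \cite{Lu2,Ta1}, together with the compatibility of the cell order with the closure order \cite{Ge}.

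(3.4) For $x$ in the affine Weyl group let $\widehat\bO(x)$ be the nilpotent orbit of $\widehat G$ attached to its two--sided cell \cite{Lu1}, so that $\widehat\bO(1)$ is regular. The cell order corresponds to the closure order \cite{Be2}. {\it For $x\in W_H$ one has $\widehat\bO(xw_H)\le d(G\cdot\bO_H(x))$.} Indeed $\widehat\bO(xw_H)$ is given by truncated induction \cite[\S6]{Lu1}, so it is the Sommers dual of $(H,\bO_H(x))$ \cite{So}, and the inequality for Sommers duals is in \cite[\S2]{Ac}.

(3.5) Let $\cT_x$ be the indecomposable $I$--constructible tilting sheaf on $\Gr$ indexed by a minimal coset representative $x$, and let $\cA$ be any $I$--constructible complex. {\it There is a finitely generated graded $\widehat G$--equivariant module $M$ over the ring of functions on the nilpotent cone, with linear functions in degree $2$, which is supported on the closure of $\widehat\bO(x)$ and satisfies}
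$$\Hom(\cT_x,\cA*S_V[j])=(M^j\otimes V)^{\widehat G}.$$
Under the equivalence of \cite{ABG} with a block of the quantum group, $M$ is an Ext group over the small quantum group. Its finite generation is in \cite{GK}, and the support is given by Bezrukavnikov's theorem on tilting modules \cite{Be1}. These categories of sheaves are the same over $\bF$ and $\mathbb C$ \cite[\S6]{BBD}.

\medskip\noindent{\it Proof of Proposition 3.2}.
Let $\cA$ be the constant sheaf on the $I$--orbit of the base point, extended by zero. Let $\cW_H$ be the Artin--Schreier sheaf on $N_HB_H/B_H$, extended by zero to $H/B_H$. This extension is clean by the proof of Proposition 3.1. So convolution with $\cW_H$ is, up to shift, both the $!$--averaging and the $*$--averaging against the character of $N_H$, and it is $t$--exact up to shift. Moreover $\cW$ is a shift of $\cW_H*\cA$.

Let $\Theta$ be the $!$--average of $\cW_H$ under the unipotent radical of $B_H$. By adjunction, the group in the proposition is
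$$\Hom(\Theta*\cA,\cA*S_V[j+j_0])$$
for a fixed $j_0$.

Suppose $e_0\notin\overline{\bO_H(x)}$. By (3.3), all trace functions of the shifted perverse sheaf $\cW_H*\IC_x$ vanish. So it is zero, and $\Hom^\bullet(\Theta,\IC_x)=0$. The minimal projective resolution of $\Theta$, which is finite, therefore involves only the projective covers of those $\IC_x$ with $e_0\in\overline{\bO_H(x)}$. For such $x$ we have $\widehat\bO(xw_H)\le d(\bO)$, by (3.4).

The projective cover of $\IC_x$ is the convolution of the tilting sheaf of $xw_H$ with the standard sheaf of $w_H$ \cite{BBM}. Every $I$--constructible complex on $\Gr$ is a finite complex of tilting sheaves, and convolution with the free--monodromic tilting sheaf of $xw_H$ takes these to sums of $\cT_{x'}$ with $x'$ below $xw_H$ in the two--sided order \cite{BY}. Thus $\Theta*\cA$ is a finite extension of shifts of sheaves $\cT_{x'}$ with $\widehat\bO(x')\le d(\bO)$.

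By (3.5) it remains to bound the degrees of $(M\otimes V)^{\widehat G}$ when $M$ is supported on $\overline{d(\bO)}$. Filtering $M$, we may assume that it is torsion free on the closure of one orbit. Let $\hat e$ be a point of this orbit and $\hat h$ its neutral element. An invariant element is determined by its value at $\hat e$. A combination of $\hat h$ with the grading fixes $\hat e$, and acts on the fiber of $M$ there with finitely many weights. So the degree of an invariant differs by a bounded amount from an eigenvalue of $\hat h$ on $V$. These eigenvalues are at most $|V|$.\epf

\sect{4.\ \ Some Sheaf Theory}

Let $Y$ be the stack of $G$--bundles on $X$ with a trivialization along a divisor $D$, in which $v$ has multiplicity $2n$. We also allow flags at finitely many further points; all these data form the level. The stabilizers of $Y$ are unipotent. Complexes are taken over $\bF$, and are assumed to come from mixed complexes over a finite field. We use the perverse $t$--structure and the results of \cite{BBD}. A functor has {\it amplitude} $\le a$ if it takes $D^{\le0}$ to $D^{\le a}$.

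The group $\mathbf J$ acts on $Y$. Let $\cD(Y)$ be the full subcategory of complexes which are equivariant against $\eta^*\cL_\psi$. It is stable under perverse truncation and subquotients, and under Hecke functors away from $v$. Everything below also holds for $\psi^{-1}$, so we may use Verdier duality.

Let $w\in X(\bF)$ be outside the level, with a local coordinate $\varpi$. Let $Y_w\to Y$ be the torsor of trivializations at $w$. As usual we replace it by a quotient of finite type, and shift pullbacks to it so that they are $t$--exact. A complex $\cK$ on $\Gr$ defines a functor
$$T_{\cK,w}\cF=\operatorname{pr}_*(\operatorname{act}^*\cF\otimes\cK),\qquad Y_w\xleftarrow{\ \operatorname{pr}\ }Y_w\times\Gr\xrightarrow{\ \operatorname{act}\ }Y .$$
For $\cK=S_V$ it descends to the Hecke functor $T_{V,w}$ on $Y$, and $T_{\cK*S_V,w}=T_{\cK,w}T_{V,w}$. By Proposition 3.1 and Artin's vanishing theorem, $T_{\cW,w}$ is $t$--exact and preserves purity and weights.

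Let $L\colon S_V\to S_V[2](1)$ be the equivariant Chern class of an ample line bundle on $\Gr$. If $\cF$ is a pure perverse sheaf, the relative hard Lefschetz theorem gives
\[
L^j\colon\pH^{-j}(T_{V,w}\cF)\xrightarrow{\ \sim\ }\pH^j(T_{V,w}\cF)(j).\tag{4.1}
\]

\stm{Lemma 4.2} {\it If $\cF$ is pure and perverse, then $T_{\cW,w}T_{V,w}\cF$ lies in $D^{\le|V|+C}$.}

\pf The map induced by $L^j$ on $\cW*S_V$ lies in $\Hom(\cW,\cW*S_{V\otimes V^*}[2j])$. By Proposition 3.2 it vanishes if $2j>2|V|+C$. The exact functor $T_{\cW,w}$ then takes the isomorphism (4.1) to zero.\epf

The next lemma allows the Whittaker transform to be taken at a different point.

\stm{Lemma 4.3} {\it Let $\cF$ be pure and perverse, and let $\cG=\pH^j(T_{V,w}\cF)$ with $j>|V|+C$. Then $T_{\cW,w'}\cG=0$ for all $w'$ in a dense open subset of $X$. The constant does not depend on $w$.}

\pf We may assume that the level has no flags. Let $X'$ be a neighborhood of $w$, disjoint from $D$, with an \'etale coordinate, and let $w'\in X'(\bF)$. Enlarge $\bF_q$ so that everything is defined over it.

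Put $E=V\otimes V^*$, and let $\xi\colon S_{\mathbf 1}\to S_E[2j](j)$ be adjoint to $L^j$. The map $L^j$ on $T_{V,w}\cF$ factors through the map induced by $\xi$ on the object $T_{V,w}\cF$. By (4.1), this object is the sum of its shifted perverse cohomology sheaves, and $L^j$ identifies the summand of degree $-j$ with that of degree $j$. It follows that $\xi\colon\cG\to T_{E,w}\cG[2j](j)$ has a left inverse $a$ over $\bF$.

Let $\cH$ be the sheaf on $X'$ of compactly supported cohomology, in degree $2j$, of the stack of shtukas of level $D$ with one leg and coefficients $S_E$. For the trivial representation, the cohomology is the space $C_c$ of finitely supported functions on $Y(\bF_q)$. So $\xi$ induces a map from the constant sheaf $C_c$ to $\cH(j)$. By Xue's theorem \cite{Xu}, $\cH$ is ind--lisse. Hence the kernel $\mathcal N\subset C_c$ of this map is the same at all points of $X'$.

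The stack of shtukas is the intersection of the Hecke correspondence with the graph of Frobenius. The Lefschetz--Verdier pairing of $a$ with the Frobenius correspondence of $\cG$ is thus a functional on $\cH_w(j)$. Explicitly, $a$ maps the kernel of $T_{E,w}[2j](j)$ on $Y\times Y$ to $\cG\boxtimes\mathbb D\cG$; one restricts to the graph, maps $\Fr^*\cG\otimes\mathbb D\cG$ to the dualizing complex, and integrates. This construction is natural in the kernel. So its composite with $C_c\to\cH_w(j)$ is the functional attached to the identity of $\cG$. By the equality of true and naive local terms \cite{GV}, that is integration against the trace function $f_{\cG}$. We conclude that $f_{\cG}$ annihilates $\mathcal N$.

On the image of $C_c$ in $\cH_{w'}$, Frobenius acts by $q^j$. The Hecke operators at $w'$ commute with $\xi$ over $X'-\{w'\}$, hence also at $w'$. The Eichler--Shimura relation \cite[Propositions 6.2 and 7.1]{La} says that $\sum_i(-1)^i\Fr^{\dim E-i}\,T_{\Lambda^iE,w'}$ vanishes on $\cH_{w'}$. Therefore $\sum_i(-q^{-j})^iT_{\Lambda^iE,w'}$ maps $C_c$ into $\mathcal N$. Since $E$ is self--dual, transposition gives
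$$\sum_i(-q^{-j})^i\,T_{\Lambda^iE,w'}f_{\cG}=0 .$$

The same holds over every finite extension of $\bF_q$. Applying $T_{\cW,w'}$ and Chebotarev's theorem, we obtain
$$\sum_i(-1)^i\,[T_{\cW,w'}T_{\Lambda^iE,w'}\cG(ij)]=0$$
in the Grothendieck group of mixed sheaves on any quasi--compact open set. The term $i=0$ is perverse and has the same weight $\omega$ as $\cG$. We have $|\Lambda^iE|\le2i|V|$. So by Lemma 4.2 and purity, the perverse constituents of the term $i\ge1$ have weights at most $\omega+2i|V|+C-2ij<\omega$. The term $i=0$ must therefore vanish.\epf

We now use the condition at $v$.

\stm{Lemma 4.4} {\it If $\cG\in\cD(Y)$ and $T_{\cW,w'}\cG=0$ for all $w'$ in a dense open subset of $X$, then $\cG=0$.}

\pf By constructibility the vanishing also holds at the geometric generic point. Fix a geometric point above $v$, again called $v$. Let $S=\operatorname{Spec}\bF[[s]]$, and let $w$ be the $S$--point $t=s$ of $X$. For an $S$--algebra $R$, let $\cO(R)$ be the completion of $R[t]$ along $t(t-s)$. Define group schemes over $S$ by
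$$\mathcal U_0=\exp(\fn_0\otimes\cO),\qquad \mathcal U_1=\gamma(t-s)^{-1}\,\mathcal U_0\,\gamma(t-s).$$
The total residue of $t^{-2n}\la e,\log\cdot\,\ra dt$ is a homomorphism $\eta\colon\mathcal U_1\to\mathbb G_a$. On $\mathcal U_0$ it is the pullback of $\eta|_{N_0}$. The quotient $A=\mathcal U_1/\mathcal U_0$ is an affine space over $S$, and we choose a section $A\to\mathcal U_1$.

Let $\widetilde Y\to Y\times S$ classify trivializations along $v+w$, to a high order, extending the level at $v$. Regluing defines a smooth map $\operatorname{act}\colon\widetilde Y\times_SA\to Y\times S$. Put $\cE=\operatorname{act}^*\cG\otimes\eta^*\cL_\psi^{-1}$, and let $\operatorname{pr}$ be the projection to $\widetilde Y$. Since $\cG$ does not depend on $s$, the nearby cycles $\Psi\cE$ equal the restriction $\cE_0$ of $\cE$ to the special fiber.

On the geometric generic fiber $v$ and $w$ are distinct. With $\varpi=t-s$, the space $A$ becomes $\gamma(\varpi)^{-1}N[[\varpi]]\gamma(\varpi)/N[[\varpi]]$, and the component at $v$ contributes nothing, by equivariance. The expansion of $-t^{-2n}e$ at $w$ lies in the open orbit on $\fg_{-2}$ of the centralizer of $\gamma$. It can therefore be conjugated to $e_0$ by a power series in that centralizer. Since $\gamma(\varpi)^{-1}N[[\varpi]]\gamma(\varpi)\supset N^\flat$, the complex $\operatorname{pr}_!\cE$ is there a further $!$--average of $T_{\cW,w}\cG$. So it is zero. The map which forgets supports on the special fiber factors as
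$$\operatorname{pr}_!\cE_0\to\Psi\operatorname{pr}_!\cE\to\Psi\operatorname{pr}_*\cE\to\operatorname{pr}_*\cE_0 .$$
It is therefore the zero map.

On the special fiber $A=N_1/N_0$, and $N_1\subset G(\cO_v)$. So $\cE_0$ is pulled back from the complex $\cG(yu)\otimes\cL_\psi^{-1}(\eta(u))$ on $Y\times A$, which we also call $\cE_0$. Translating $y$ by $g\in K_v(n)$ tensors it with $\cL_\psi(\eta(u^{-1}gu))$. This is the character of the vector group $\mathbf V=K_v(n)/K_v(2n)$ given by
$$o(u)=\Ad(u)e'\equiv e'+[\log u,e]\pmod{t^n}.$$
By the definition of $\fn_0$, the map $o\colon A\to\mathbf V^*$ is a closed embedding. Choose a section $\mathbf V\to K_v(n)$ and pull back along the resulting smooth map $Y\times\mathbf V\to Y$. Then $\operatorname{pr}_!\cE_0$ and $\operatorname{pr}_*\cE_0$ become, up to shift, the $!$ and $*$ Fourier transforms of $o_*\cE_0$. The map between these is an isomorphism, and the Fourier transform is an equivalence \cite{KL}. As that map is zero, we get $\cE_0=0$, and so $\cG=0$.\epf

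Applying Lemmas 4.3 and 4.4, and (4.1), to the graded pieces of the weight filtration, we obtain:

\stm{Theorem 4.5} {\it If $\cF\in\cD(Y)$ is perverse, then $\pH^j(T_{V,w}\cF)=0$ for $|j|>|V|+C$ and all $w$ outside the level.}
\medskip

Let $Y^I$ be obtained from $Y$ by adding a flag at $w$. For dominant $\mu$, let $p_1,p_2\colon\Hk_\mu\to Y^I$ be the correspondence of the Iwahori double coset of $\mu(\varpi)$. Both maps are affine space bundles of rank $l=\la2\rho,\mu\ra$. The functors $p_{1!}p_2^*[l]$ and $p_{2!}p_1^*[l]$ are convolutions with standard perverse sheaves. Up to Tate twists they are inverse to $p_{2*}p_1^*[l]$ and $p_{1*}p_2^*[l]$, respectively.

\stm{Corollary 4.6} {\it For every variety $Z$, the functors $p_{1!}p_2^*[l]$ and $p_{2!}p_1^*[l]$ have amplitude $\le\la h,\mu\ra+C$ on $\cD(Y^I\times Z)$, with $C$ independent of $Z$.}

\pf The condition $D^{\le0}$ can be checked on the fibers over a stratification of $Z$, so we may take $Z$ to be a point. Convolution with Gaitsgory's central sheaf $Z_V$ is the nearby cycles of $T_{V,w'}$ as $w'\to w$ \cite{Ga}. So it satisfies the two--sided bound of Theorem 4.5.

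By \cite{AB} there is a triangulated functor from equivariant coherent complexes on the flag variety of $\widehat G$ which takes $V\otimes\cO(\lambda)$ to $Z_V*J_\lambda$. The Wakimoto sheaves $J_\lambda$ are multiplicative in $\lambda$, costandard in one chamber and standard in the opposite one. Let $\cO(\lambda)$ be globally generated, with space of sections $V$. The linear resolution of the $m$--th power of the irrelevant ideal of $\operatorname{Sym}V$ gives a resolution of $\cO(m\lambda)$ with terms $V_i\otimes\cO(-i\lambda)$, where $0\le i<\dim V$ and $V_i\subset V^{\otimes(m+i)}$. This and its dual show that $J_{\pm m\lambda}$ moves perverse degrees by at most $m|V|+C_\lambda$ in either direction. Apply this to a finite set of generators $\lambda$ of the chamber, and use Verdier duality.\epf

We pass to a ramified point. Let $u$ be a geometric point of $D$ not above $v$, and let $K_u$ be the corresponding congruence subgroup. For dominant $\nu$, let $T_\nu$ be the functor $p_{1!}p_2^*[\la2\rho,\nu\ra]$ on $Y$ defined by the double coset $K_u\nu(t_u)K_u$.

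\stm{Proposition 4.7} {\it The functor $T_\nu$ has amplitude $\le\la h,\nu\ra+C$ on $\cD(Y)$.}

\pf (a) {\it It suffices to prove the bound over a fixed non--empty quasi--compact open set.} Add to the level a flag at an auxiliary point. Convolution $\Phi_s$ there with the costandard sheaf of an affine simple reflection $s$ is right $t$--exact and commutes with $T_\nu$. If $\cG$ is the top perverse cohomology of $T_\nu\cF$, then $\pH^0(\Phi_s\cG)$ is the cohomology of $T_\nu\Phi_s\cF$ in the same degree. Suppose that the support of $\cG$ meets a fiber of the $\mathbb P^1$--fibration of type $s$ without containing it. Then it is finite over the base near that fiber, so the support of $\pH^0(\Phi_s\cG)$ contains the fiber. By strong approximation any two points of $Y(\bF)$ are joined by a chain of such fibers. We may thus replace $\cF$ by another object of $D^{\le0}$ so that $\cG$ is non--zero on a given open set $Y_0$.

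(b) {\it Harder--Narasimhan strata.} Let $Y^0$ be $Y$ with the level at $u$ forgotten, let $Y'$ be $Y$ or $Y^0$, and let $w$ be a further auxiliary point. Let $\theta$ be a Harder--Narasimhan type, with standard parabolic $P$ and Levi subgroup $M$. We write $i_\theta$ for the inclusion of the stratum, or of any inverse image of it. Let $\iota_\lambda\colon\cB_\lambda\to Y'^I$ classify $P$--reductions which contain the flag at $w$ and whose $M$--bundle is semistable of degree $\lambda$. Up to a finite universal homeomorphism, $\cB_\theta$ is a $P/B$--bundle over the stratum \cite{Sc}.

Choose a dominant $\mu\in X_*(T)$, central in $M$, such that $\lambda=\theta-\mu$ is bounded. Only finitely many stacks $\cB_\lambda$ arise. They are of finite type with unipotent stabilizers. So pullback along $\iota_\lambda$ and integration over $\cB_\lambda$ move degrees by a bounded amount, also in the presence of parameters. The same is true of tensoring with any constructible sheaf on $\cB_\lambda\times\cB_\lambda$, because closed subsets of a fixed affine chart are cut out by a bounded number of equations.

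Since $\mu$ is central in $M$, the pullback of $p_1\colon\Hk_\mu\to Y'^I$ along $\iota_\theta$ is an affine space bundle $a\colon\cB_\lambda\to\cB_\theta$ of rank $l$, on which $p_2$ induces $\iota_\lambda$. As $\dim\cB_\theta=\dim\cB_\lambda-l$, the stabilizers of $\cB_\theta$ have dimension at least $l-C$. The functor $a^*a_!$ is given by a kernel on $\cB_\lambda\times\cB_\lambda$. The non--zero stalks of this kernel are compactly supported cohomology groups of those unipotent stabilizers, so it lies in degrees $\ge2l-C$. Hence $a_!D^{\ge0}\subset D^{\ge l-C}$, and dually $a_*$ has amplitude $\le C-l$.

For $\cF\in\cD(Y^I\times Z)$ put $\cF'=p_{2!}p_1^*\cF[l]$. Then $\cF=p_{1*}p_2^!\cF'[-l]$, and base change gives $\iota_\theta^!\cF=a_*\iota_\lambda^!\cF'[-l]$. With Corollary 4.6 this proves:

(4.8) {\it $i_\theta^!$ has amplitude $\le\la h,\theta\ra+C$ on $\cD(Y\times Z)$, uniformly in $\theta$ and $Z$.}

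(c) {\it A filtration.} Let $\cH$ classify a point of $Y$, a point of $Y^0$ and a modification between them at $u$ bounded by $\nu$. The projection $\bar p\colon\cH\to Y$ is proper. For $\cF\in\cD(Y)$ in $D^{\le0}$ we have $T_\nu\cF=\bar p_*\cK$, where $\cK$ is obtained by integrating over the level structures at $u$ on the second bundle.

Trivialize the second bundle at $u$. The first is then given by a point $g$ of a variety $Z\subset G(\bF((t_u)))/K_u$, and $\cK$ becomes the smooth pullback of the following complex on $Y\times Z$:
$$(y,g)\longmapsto R\Gamma_c\big(\kappa\in G(\bF[[t_u]])/K_u,\ \cF(y\kappa)\otimes\mathcal Q(\kappa^{-1}g)\big).$$
Here we use an algebraic choice of representatives $\kappa$, and $\mathcal Q$ is the perverse constant sheaf on $K_u\nu(t_u)^{-1}K_u/K_u$, extended by zero. This complex belongs to $\cD(Y\times Z)$ and to $D^{\le C}$. Stratify $\cH$ by the type $\theta$ of the second bundle. By (4.8), $i_\theta^!\cK\in D^{\le\la h,\theta\ra+C}$.

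Over $Y_0$ only finitely many $\theta$ occur. They satisfy $\la h,\theta\ra\le\la h,\nu\ra+C$, as one sees by comparing maximal slopes of the vector bundles attached to the fundamental weights. Since $\cK$ is an iterated extension of the $i_{\theta*}i_\theta^!\cK$, it remains to prove (d).

(d) {\it The functor $\bar p_*i_{\theta*}$ has amplitude $\le C$.} Pull back the stacks of (b), for $Y'=Y^0$, to $\cH$. A complex on the stratum is a summand of the direct image of its pullback to the $P/B$--bundle. So it is enough to bound $\bar p_*\iota_{\theta*}\cG$ on $Y^I$, for $\cG\in D^{\le0}$. Smooth base change gives $p_{2*}p_1^*\iota_{\theta*}\cG[l]=\iota_{\lambda*}\cG'$, where $\cG'=a^*\cG[l]\in D^{\le0}$. Thus $\iota_{\theta*}\cG$ is the convolution at $w$ of $\iota_{\lambda*}\cG'$ with a perverse sheaf.

Consequently $\bar p_*\iota_{\theta*}\cG$ is the direct image of a twisted product lying in $D^{\le0}$. The stack carrying it classifies a point of $Y^I$, a point of $\cB_\lambda$, and an isomorphism between them away from $u$ and $w$ with bounded poles. This stack is affine over $Y^I\times\cB_\lambda$. Artin's theorem and the boundedness of integration over $\cB_\lambda$ finish the proof.\epf

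\sect{5.\ \ Counting Points}

Let $x,u,v$ be distinct places. Let $D$ be a divisor over $\bF_q$ containing $x$ and $u$, with multiplicity $2n$ at $v$. Let $K=\prod K_z$ be its congruence subgroup and $Y$ its stack of bundles. Let $\nu_x,\nu_u\in|W|X_*(T)$ be dominant, with $\nu_x$ regular, and assume that
\[
\deg(x)\la\omega,\nu_x\ra+\deg(u)\la\omega',\nu_u\ra\ne0\tag{5.1}
\]
whenever $\omega$ and $\omega'$ are $W$--conjugates of the same fundamental weight. Below, $z$ runs through $\{x,u\}$. Put
$$\bt_z=\nu_z(t_z),\qquad l(\nu)=\sum_z\deg(z)\la2\rho,\nu_z\ra,\qquad h(\nu)=\sum_z\deg(z)\la h,\nu_z\ra .$$

The space $L^2(G(k)\backslash G(\bA_k)/K)$ has an orthonormal basis $(\epsilon_y)$ supported on the double cosets. Let $R$ be the operator $q^{-l(\nu)/2}\prod_z1_{K_z\bt_zK_z}$. Its $m$--th power is the same operator for $m\nu$. A prime will denote the part away from $x$ and $u$. Let $f$ be a compactly supported $K'$--biinvariant function on $G(\bA_k')$ with $f=e_\chi*f*e_\chi$, where $e_\chi$ is the idempotent of $(J,\chi)$.

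\stm{Proposition 5.2} {\it There is an increasing exhaustive sequence of finite sets $\Sigma_m$ of double cosets, of size polynomial in $m$, such that for large $m$ we have $\la fR^m\epsilon_y,\epsilon_y\ra=0$ for $y\notin\Sigma_m$, and
$$\sum_y\la fR^m\epsilon_y,\epsilon_y\ra=O\big(q^{m(h(\nu)+C)/2}\big).$$
The implied constant may depend on $\nu$ and $f$, but $C$ does not.}

\pf Let $\Sht$ classify $y\in Y$ with a modification from $y$ to $\Fr(y)$ of type $K_z\bt_zK_z$ at all points above $x$ and $u$. It is a Deligne--Mumford stack, and $G(\bA'_k)$ acts on its tower of level structures.

(a) {\it Two counts.} Let $\breve k=k\otimes\bF$, and use the same accent for the adeles and level subgroups of $X_{\bF}$. Consider triples $(b,g,\delta)$ modulo $G(\breve k)$. Here $b,\delta\in G(\breve k)$, the element $\delta$ commutes with $\varphi=b\,\Fr$, and $g=(g',g_x,g_u)$, where $g'\in G(\breve\bA')/K'$ satisfies $b\,\Fr(g')=g'$ and $g_z\in G(\breve k_z)/\breve K_z$. Give such a triple the weight $f(g'^{-1}\delta g')$, divided by the order of its stabilizer. We impose one of the following conditions at both $z$:
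\begin{align*}
&\text{(A)}\quad g_z^{-1}\varphi(g_z)\in\breve K_z\bt_z\breve K_z,&&\delta g_z\breve K_z=\varphi^m(g_z)\breve K_z;\\
&\text{(B)}\quad g_z^{-1}\varphi(g_z)\in\breve K_z,&&g_z^{-1}\delta g_z\in\breve K_z\bt_z^m\breve K_z .
\end{align*}
Bundles on $X_{\bF}$ are generically trivial. So the triples (A) are the fixed points on $\Sht$ of $\Fr^m$ composed with the Hecke correspondence of $f$. In (B), $\varphi$ descends the bundle to $\bF_q$, and the weighted count is $q^{ml(\nu)/2}\sum_y\la fR^m\epsilon_y,\epsilon_y\ra$.

Let $M_z$ be the centralizer of $\nu_z$, and put $\breve K_M=\breve K_z\cap M_z$. In both cases $g_z^{-1}\delta g_z\in\breve K_z\bt_z^m\breve K_z$. By the usual successive approximation in the Iwahori factorization, the representative $g_z$ can be chosen so that $g_z^{-1}\delta g_z\in\bt_z^m\breve K_M$. An element of this coset determines $\nu_z$ through the valuations of its eigenvalues. Since $\varphi(g_z)$ has the same property as $g_z$, we get $g_z^{-1}\varphi(g_z)\in M_z$. For such representatives the two conditions reduce to
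\[
\text{(A)}\quad g_z^{-1}\varphi(g_z)\in\bt_z\breve K_M,\qquad\qquad\text{(B)}\quad g_z^{-1}\varphi(g_z)\in\breve K_M.\tag{5.3}
\]

(b) {\it Ellipticity.} Since $\nu_x$ is regular, $\delta$ is strongly regular. Its image $\ba$ in $T/W$ is $k$--rational and defines a torus $T_{\ba}$ over $k$. Over $\breve k$ this torus is the centralizer of $\delta$, and its Frobenius is conjugation by $\varphi$. The cocharacters $g_z\nu_zg_z^{-1}$ of $T_{\ba}$ are defined over $k_z$ and depend only on $\ba$. Their values at $t_z$ form an element $\bt_{\ba}\in T_{\ba}(\bA_k)$, which is a $|W|$--th power.

Suppose that $T_{\ba}$ is isotropic. Its Galois group $\Gamma\subset W$ then fixes a conjugate $\omega$ of a fundamental weight, and $\omega(\delta)\in k^\times$. By (5.1), the places $x,u$ contribute a non--zero multiple of $m$ to the degree of its divisor. The contribution of the other places is bounded in terms of the support of $f$, and is zero if $g'^{-1}\delta g'\in K'$. So $T_{\ba}$ is anisotropic when $m$ is large, and for every $m$ when $g'^{-1}\delta g'\in K'$.

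(c) {\it The counts agree for large $m$.} Let $k_1$ be the splitting field of $T_{\ba}$, and write $\bt_{\ba}=\bt_0^{|\Gamma|}$ with $\bt_0\in T_{\ba}(\bA_k)$. As an adelic point of the split torus over $k_1$, the element $\bt_0$ has degree in $X_*(T)^\Gamma=0$. By Lang's theorem, for the Jacobian and for the local units, it has the form $\vartheta^{-1}\beta\,\Fr(\vartheta)$, with $\beta$ rational and $\vartheta$ adelic over $k_1\otimes_{\bF_q}\bF$. Taking norms, we find $\beta_{\ba}\in T_{\ba}(\breve k)$ and $\vartheta_{\ba}\in T_{\ba}(\breve\bA)$ with
$$\vartheta_{\ba}^{-1}\beta_{\ba}\,\Fr(\vartheta_{\ba})=\bt_{\ba}.$$
Fix such a pair for each $\ba$. The substitution $(b,g,\delta)\mapsto(\beta_{\ba}b,\vartheta_{\ba}g,\delta)$ is invertible and compatible with $G(\breve k)$. It preserves $g^{-1}\delta g$ and multiplies $g^{-1}\varphi(g)$ by $(1,\bt_x,\bt_u)$. By (5.3) it is a weight preserving bijection from (B) to (A).

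(d) {\it Finiteness.} By reduction theory \cite{Ha}, every bundle over a finite or algebraically closed field has a $B$--reduction whose degree $\theta$ satisfies $\la\alpha,\theta\ra\ge-C$ for all simple $\alpha$. Consider a generic isomorphism, with poles of total order at most $r$, between two bundles with such reductions of the same degree. If $\la\alpha,\theta\ra>C(r+1)$, it preserves the highest weight line in the Weyl module of the fundamental weight $\omega_\alpha$, for reasons of degree. So it respects the reductions to the maximal parabolic $P_\alpha$.

For a triple (B), with $m$ large, this would give $\delta\in P_\alpha(k)$ if $\la\alpha,\theta\ra$ exceeded a suitable multiple of $m$. That contradicts (b). The number of points of $Y(\bF_q)$ with a given $\theta$ is bounded, and this provides the sets $\Sigma_m$.

A point of $\Sht(\bF)$ is fixed by some $\Fr^m$, so it gives a triple (A) with $g'^{-1}\delta g'\in K'$. If $\la\alpha,\theta\ra$ is large in terms of $\nu$, then both $\varphi$ and the isomorphism $\delta^{-1}\varphi^m$ respect the $P_\alpha$--reduction. Hence so does $\delta$, and $\omega_\alpha$ defines a $k$--rational character of $T_{\ba}$. This again contradicts (b). Thus $\Sht$ is of finite type.

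(e) {\it The $\chi^{\pm1}$--isotypic parts of $H^j_c(\Sht)$ vanish for $j>l(\nu)+h(\nu)+C$.} Let $\Sht^+$ classify $y\in Y$, $g\in\mathbf J$ and a modification of the above type from $y$ to $\Fr(y)g$. The map $(y,g)\mapsto(yg,\Fr(g)^{-1}g)$ makes $\Sht\times\mathbf J$ a $\mathbf J(\bF_q)$--torsor over $\Sht^+$. So, up to a fixed shift, the isotypic parts are the groups $H_c^\bullet(\Sht^+,\eta^*\cL_\psi^{\pm1})$.

Let $Y_a\subset Y$ be the locus where the stabilizer has dimension $a$, and let $y\in Y_a(\bF)$. The $!$--direct image $\cF_y$ of $\eta^*\cL_\psi^{\pm1}$ under $g\mapsto\Fr(y)g$ is equivariant and lies in $D^{\le a+C}$. Apply to it the functors $T_{\nu_z}$ at all points above $x$ and $u$. The stalk at $y$ of the result, shifted by $[-l(\nu)]$, is the cohomology of the fiber of $\Sht^+$ over $y$. Taking this stalk has amplitude $\le a$. By Proposition 4.7 the cohomology of the fiber therefore lies in degrees at most $l(\nu)+h(\nu)+2a+C$.

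On the other hand $\dim Y_a\le C-a$. Indeed, take a $B$--reduction as in (d) at a generic point of $Y_a$. Then $a\le\la2\rho,\theta\ra+C$ by Riemann--Roch, while the stack of $B$--bundles of degree $\theta$ has dimension at most $C-\la2\rho,\theta\ra$. Integration over $Y_a$ adds at most $2\dim Y_a$ to the degree, and (e) follows.

Finally, raise the level at another place so that $\Sht$ becomes a quasi--projective scheme. By Fujiwara's theorem \cite{Fu}, for large $m$ the count (A) is the alternating trace of $\Fr^m\circ f$ on $H^\bullet_c(\Sht)$. Only the isotypic parts in (e) contribute. By Deligne's theorem the eigenvalues of Frobenius on $H^j_c$ have absolute value at most $q^{j/2}$. Together with (a) and (c) this proves the proposition.\epf

\sect{6.\ \ Proof of the Main Result}

By a discrete automorphic representation we mean an irreducible space of automorphic forms which have a unitary central character and are square integrable modulo the center.

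\stm{Theorem 6.1} {\it Let $G$ be a split connected reductive group over a global function field $k$, satisfying (2.1), and let $\pi$ be a discrete automorphic representation of $G(\bA_k)$. Suppose that a nilpotent orbit $\bO$ meets $\WF(\pi_v)$ for some place $v$. Then $\pi_u$ is $h_{\bO}$--bounded for every place $u\ne v$.}

\pf We use induction on the semisimple rank. There is nothing to prove for tori.

Pull back the forms in $\pi$ to the simply connected cover of the derived group. They remain square integrable, by the criterion in terms of constant terms \cite[I.4.11]{MW2}. They span a sum of discrete representations whose local components are constituents of the restrictions of the $\pi_z$. These constituents are finite in number and conjugate under $G(k_z)$, and the isogeny is \'etale by (2.1). So both the hypothesis and the conclusion can be read on any one of them. We may therefore assume that $G$ is simply connected.

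Choose $e\in\bO\cap\WF(\pi_v)$, and then $(J,\chi)$ by Lemma 2.5. Choose a place $x\ne u,v$ where $\pi$ is unramified. Choose $D$ as in Section 5, such that $\pi^K\ne0$ and $K_u$ is small enough to detect all the eigenvalues in Definition 2.3.

By the spectral decomposition \cite{MW2},
$$L^2(G(k)\backslash G(\bA_k)/K)=L_d\oplus L_c .$$
The discrete part $L_d$ is finite dimensional. The part $L_c$ is contained in a finite sum of direct integrals, over compact tori, of the spaces $\Ind(\tau\otimes\zeta)^K$. Here $\tau$ is discrete on a proper Levi subgroup and $\zeta$ is a unitary unramified character.

The restriction of $\Ind(\tau_v\otimes\zeta_v)$ to $G(\cO_v)$ does not depend on $\zeta$. So there is a character $\chi'=\chi_{e,m,r}$ which occurs in $\pi_v$, but in none of the finitely many families with $e\notin\WF(\Ind\tau_v)$. As $\pi_v$ is irreducible, there is $g\in G(k_v)$ with $e_{\chi'}g\,e_\chi\ne0$ on $\pi_v$. Let $f$ be $e_\chi g^{-1}e_{\chi'}g\,e_\chi$ at $v$ and the unit elsewhere. It is a positive operator, it is non--zero on $\pi^K$, and it kills those families.

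By Lemma 2.4(b) and the induction hypothesis, the remaining families are $h$--bounded at $x$ and $u$. For any $\nu$ as in Section 5, the operator $R$ acts on them by a compact family of matrices of spectral radius at most $q^{h(\nu)/2}$. Hence, for some $c_1$,
\[
\|fR^m|_{L_c}\|=O(m^{c_1}q^{mh(\nu)/2}).\tag{6.2}
\]

We claim that every eigenvalue $\beta$ of $R$ on $\pi^K$ satisfies
\[
|\beta|\le q^{(h(\nu)+C)/2},\tag{6.3}
\]
where $C\ge0$ is the constant of Proposition 5.2. Suppose not. Let $\Pi$ be the spectral projection of $R|_{L_d}$ for $\beta$, extended by zero on $L_c$. It commutes with the positive operator $f$, and $f\Pi$ is non--z on $\pi^K$. So $\operatorname{tr}(f\Pi)>0$.

Let $d_0=\dim L_d$. By Hermite interpolation there are polynomials $P_m$ of degree less than $d_0$, with coefficients $O(m^{d_0}|\beta|^{-m})$, such that $R^mP_m(R)=\Pi$ on $L_d$. By (6.2), the norm of $fR^mP_m(R)-f\Pi$ decreases exponentially with $m$. Sum the diagonal entries of this operator over the set $\Sigma_{m+d_0}$. That set has polynomial size, so the sum tends to $0$. The contribution of $fR^mP_m(R)$ tends to $0$ by Proposition 5.2, whereas that of $f\Pi$ tends to $\operatorname{tr}(f\Pi)$. This contradiction proves (6.3).

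Now let $\nu_0$ be dominant, and let $\beta_u$ be an eigenvalue of $\nu_0(t_u)$ on the normalized Jacquet module of $\pi_u$. Fix a regular dominant $\nu_x\in|W|X_*(T)$ which is orthogonal to no conjugate of a fundamental weight. Since $\pi_x$ is unramified, its Jacquet module along $B$ is non--zero; let $\beta_x\ne0$ be an eigenvalue of $\nu_x(t_x)$ on it. For every large multiple $j$ of $|W|$, the pair $(\nu_x,j\nu_0)$ satisfies (5.1). Then (6.3) gives
$$|\beta_x|\,|\beta_u|^j\le q^{C/2}\,q_x^{\la h,\nu_x\ra/2}\,q_u^{j\la h,\nu_0\ra/2}.$$
Letting $j\to\infty$, we obtain $|\beta_u|\le q_u^{\la h,\nu_0\ra/2}$.\epf

\sect{7.\ \ Ramanujan Conjecture}

We keep the assumptions of Theorem 6.1 on $G$ and $k$.

\stm{Corollary 7.1} {\it For a discrete automorphic representation $\pi$ of $G(\bA_k)$ the following are equivalent:

(i) $\pi_v$ is generic for at least one place $v$;

(ii) $\pi_x$ is unramified and tempered for at least one place $x$;

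(iii) $\pi_u$ is tempered for every place $u$.

\noindent If they hold, then $\pi$ is cuspidal.}

\pf Clearly (iii) implies (ii). A tempered unramified representation is a summand of a unitary principal series, and the Casselman--Shalika formula shows that it is generic. So (ii) implies (i).

Assume (i). By Lemma 2.4(a) and Theorem 6.1 for the regular orbit, $\pi_u$ is tempered for all $u\ne v$. In particular $\pi_x$ is generic at an unramified place $x\ne v$. Applying the theorem at $x$ shows that $\pi_v$ is tempered too.

The last assertion is Wallach's argument \cite{Wa}. A non--zero constant term of a square integrable form has a strictly negative central exponent. This would be an exponent of a Jacquet module of each $\pi_u$, contrary to Casselman's criterion.\epf

This gives, in our setting and without their conjectural hypotheses, the conclusions of Theorem 6.2 and Corollary 6.5 of \cite{Sh}, as well as Conjecture 6.4 there.

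To compare with the local conjectures, let $G$ be semisimple and $\pi$ cuspidal. By the main theorem of \cite{OA1} there is a nilpotent orbit $\widehat\bO_\pi$ of $\widehat G$, with dominant neutral element $h_\pi$, such that the Satake parameter of $\pi_x$ has absolute value $q_x^{h_\pi/2}$ for almost all $x$. It is the orbit of the Arthur $SL_2$ of $\pi$. An unramified representation is a Langlands quotient, so $\nu(t_x)$ has an eigenvalue of absolute value $q_x^{\la h_\pi,\nu\ra/2}$ on its Jacquet module. Theorem 6.1 therefore gives:

\stm{Corollary 7.2} {\it Let $G$ be semisimple and $\pi$ cuspidal. For every place $v$ and every orbit $\bO$ meeting $\WF(\pi_v)$, we have $h_\pi\le h_{\bO}$ in the dominance order. In particular, if $\widehat\bO_\pi\ne0$, then no local component of $\pi$ is generic.}
\medskip

The last assertion is what the enhanced Shahidi conjecture predicts for the local components of cusp forms. The first is the prediction of Jiang's local conjecture for these components, with dominance of neutral elements in place of the closure order. We have not proved the finer inequality $\widehat\bO_\pi\le d(\bO)$.

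\end{document}
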